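\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,esint,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem*{rema*}{Remark}

\begin{document}

\title[Nonexistence of Einstein fillings near spherical space forms]{Nonexistence of asymptotically hyperbolic Einstein metrics near spherical space forms in dimension 4}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
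We prove that an open set of conformal classes on $\R P^3$, containing the round one, bounds no smooth Poincar\'e--Einstein 4-manifold which is spin or has a definite intersection form. The spin statement extends to all nontrivial quotients of $S^3$ by finite subgroups of $SU(2)$, with their standard spin structure. Thus Biquard's local obstruction to desingularization becomes an obstruction to the Dirichlet problem itself.
\end{abstract}

\maketitle

\section*{Introduction}

Let $M^4$ be the interior of a compact connected manifold $\bar M$ with boundary $Y$, and let $g$ be an asymptotically hyperbolic Einstein metric on $M$. Thus $\Ric(g)=-3g$, and $x^2g$ extends to a metric on $\bar M$ when $x$ is a defining function of $Y$. The conformal class $[\gamma]$ induced on $Y$ is the conformal infinity, and we call $(M,g)$ a \emph{filling} of $(Y,[\gamma])$. A filling is always a smooth manifold here, never an orbifold. The Dirichlet problem at infinity asks which conformal classes have a filling.

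Take $Y=S^3/\Gamma$, with $\Gamma$ a finite subgroup of $SU(2)$. The round class bounds the orbifold $\HH^4/\Gamma$, and nearby classes bound Einstein orbifolds by the theorem of Graham and Lee \cite{GraLee}. Biquard \cite{Biq13,Biq16,Biq17} studied the smoothing of such a singular point $p$ by a gravitational instanton, and found the condition
\begin{equation}\label{eq:wall}
\det \bR_+(p)=0
\end{equation}
on the self-dual part of the curvature operator. It defines a wall in the space of conformal infinities, along which smooth solutions appear. Ozuch \cite{Ozu22} showed that the obstruction persists under Gromov--Hausdorff convergence, in particular for closed spin manifolds. The hyperbolic orbifold does not satisfy (\ref{eq:wall}). These results concern metrics already known to be close to an orbifold, so they do not decide whether a given conformal class has a filling.

Our main result removes this restriction. The \emph{standard} spin structure of $S^3/\Gamma$ is the one for which the constant positive spinors of $\R^4$ descend to $\R^4/\Gamma$.

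\begin{theo}\label{th:main}
Let $\Gamma\neq1$ be a finite subgroup of $SU(2)$. The round metric of $S^3/\Gamma$ has a $C^2$ neighbourhood $\cU$ such that, for every smooth $\gamma\in\cU$:
\begin{enumerate}
\item $[\gamma]$ has no filling over which the standard spin structure extends;
\item if $\Gamma=\Z_2$, then $[\gamma]$ has no spin filling, and no oriented filling with a definite intersection form.
\end{enumerate}
\end{theo}

The neighbourhood does not depend on the filling, and no bound on topology or curvature is assumed. If $\Gamma$ is cyclic of odd order, binary tetrahedral or binary icosahedral, the spin structure is unique, so there is no spin filling at all. For these conformal classes, a spin solution of the Dirichlet problem has to be singular.

For the round class itself, (1) is known from the rigidity case of the spinorial positive mass argument, see Andersson--Dahl \cite{AndDah} and Raulot \cite{Rau}. That argument needs an exact Killing spinor at infinity. The point here is that nonexistence is an open property, although smooth fillings can degenerate to orbifolds. The nonexistence theorems of Gursky--Han \cite{GurHan} and Gursky--Han--Stolz \cite{GHS} concern a given filling manifold of dimension at least 8, and rest on an index which is constant on each component of the space of positive conformal classes. Our obstruction is not constant on such a component.

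A first application concerns the degree theory proposed by Anderson \cite{And08}. On the ball, compactness for positive conformal infinities has recently been developed in \cite{Lor,MWYZ}. Theorem \ref{th:main} shows that on the minimal resolution of $\mathbb{C}^2/\Gamma$ the boundary map misses an open set of positive classes. On $T^*S^2$ its image does meet the component of the round class (section \ref{sec:other}), but it cannot have a nonzero degree over that component.

A second application is Anderson's conjecture that $\HH^4/\Z_2$ is not a limit of asymptotically hyperbolic Einstein metrics on $T^*S^2$. It was proved in \cite{Biq13} assuming a rate of convergence, and in \cite{Ozu22} assuming a weighted control at infinity. We need only pointed Gromov--Hausdorff convergence (corollary \ref{cor:anderson}), and theorem \ref{th:main} needs only convergence of the conformal infinities.

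The spin part of theorem \ref{th:main} follows from a statement in which neither $Y$ nor a reference metric is fixed. Write $s$ for the scalar curvature and $\cY$ for the Yamabe constant. If $s_\gamma\geq6$, Friedrich's inequality gives $|\lambda|\geq\frac32$ for the eigenvalues of the Dirac operator of $\gamma$. The unit sphere realizes equality and has volume $2\pi^2$.

\begin{theo}\label{th:gap}
Given $y,\delta>0$, there is $\epsilon>0$ with the following property. Let $(Y^3,\gamma)$ be a closed connected spin manifold such that
\begin{equation}\label{eq:hyp}
s_\gamma\geq6,\qquad \cY(Y,[\gamma])\geq y,\qquad \Vol(Y,\gamma)\leq2\pi^2-\delta .
\end{equation}
If its Dirac operator has an eigenvalue with $|\lambda|\leq\frac32+\epsilon$, then $[\gamma]$ has no filling over which the spin structure extends.
\end{theo}

One would like to exclude every filling near the round $\R P^3$, and we fall short of this: fillings which are both non-spin and indefinite remain possible. For larger cyclic groups, some topological hypothesis is necessary, see section \ref{sec:other}. Also, $\cU$ and $\epsilon$ come from a compactness argument and are not explicit.

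In section \ref{sec:compact} we give a criterion which forces a sequence of fillings to converge to a singular hyperbolic orbifold. In section \ref{sec:bubble} we show that this cannot happen when the blow-ups are hyperk\"ahler. The proof is local and uses no gluing, which matters because we have no uniform control of the metrics near infinity. The hypotheses of these two results are verified for spin fillings in section \ref{sec:spin}, and for definite fillings of $\R P^3$ in section \ref{sec:A1}. Section \ref{sec:other} compares the theorems with explicit metrics.

\section{Convergence to a hyperbolic orbifold}\label{sec:compact}

Conformal infinities are smooth. A filling with a $C^2$ compactification then has a smooth one \cite{CDLS}, which we use. Our Laplacian is $\Delta=\tr\nabla^2$. We begin with three known results.

\subsection*{Volume and compactness}
Li, Qing and Shi \cite[theorem 1.5]{LQS} proved that in a filling with $\cY(Y,[\gamma])>0$, every ball satisfies
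\begin{equation}\label{eq:LQS}
\Vol B_r(q)\geq\Big(\frac{\cY(Y,[\gamma])}{\cY(S^3)}\Big)^{3/2}\Vol B_r^{\HH^4}.
\end{equation}

Next, let $(M_j^4,g_j,p_j)$ be complete, with $\Ric(g_j)=-3g_j$ and $\Vol B_1(p_j)$ bounded away from $0$. By \cite{And89,BKN,Ban90} and the local $L^2$ curvature bound of \cite{CheNab}, a subsequence converges in the pointed Gromov--Hausdorff sense to a complete Einstein orbifold $(X,g,p)$ with isolated singularities. The convergence is smooth on the regular part, which is connected. The curvature of $g_j$ is unbounded near each singular point, and volumes of balls converge \cite{CheCol}. This is what ``converges'' means below.

A \emph{blow-up at $p$} is a limit, in the same sense, of a subsequence of $(M_j,t_j^{-2}g_j,q_j)$, where $q_j\to p$ and $t_j\to0$. By the same references, such limits exist. They are Ricci-flat orbifolds, possibly flat, with finitely many singular points and one end. The end is asymptotically locally Euclidean (ALE) of order 4: in suitable coordinates on its universal cover, the metric is Euclidean up to $O(r^{-4})$, with the corresponding decay of derivatives. After taking a subsequence, orientations and spin structures pass to the regular part of all these limits.

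Finally, a lower Ricci bound gives uniform Poincar\'e inequalities on balls, and the mean value inequality \cite{Sal}: if $w\geq0$ satisfies $\Delta w\geq-Kr^{-2}w$ weakly on $B_r(q)$, with $r\leq1$, then
\begin{equation}\label{eq:mean}
\sup_{B_{r/2}(q)}w^2\leq C(K)\fint_{B_r(q)}w^2 .
\end{equation}

\subsection*{The compactification}
Let $(M,g)$ be a filling of $(Y,[\gamma])$ with $s_\gamma\geq6$. For the geodesic defining function $x$ associated with $\gamma$, one has $g=x^{-2}(dx^2+\gamma_x)$ with $\gamma_x=\gamma+O(x^2)$. Following Lee \cite{Lee} and Qing \cite{Qin}, we use the positive solution of
$$ \Delta V=4V,\qquad V=\frac1x+\frac{s_\gamma}{24}\,x+O(x^2). $$
The function $xV$ is $C^3$ on $\bar M$, and the expansion can be differentiated. Put
$$ \rho=\frac1{1+V},\qquad \bar g=\rho^2g,\qquad f=1-2\rho,\qquad P=V^2-|dV|^2 . $$
Bars refer to the metric $\bar g$. On $\HH^4$ one has $V=\cosh r$, the metric $\bar g$ is that of the Euclidean unit ball, and $f$ is the square of the Euclidean radius.

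\begin{lemm}\label{lem:V}
One has $P\geq1$, hence $V\geq1$, $|dV|\leq V$ and $0\leq f\leq1$. Moreover
\begin{equation}\label{eq:bar}
\bar s=12(P-1)\geq0,\qquad |df|^2_{\bar g}=4f-\tfrac13\rho^2\bar s,\qquad \bar\Delta f=8+\tfrac23\rho\bar s .
\end{equation}
The boundary of $(\bar M,\bar g)$ has metric $\gamma$ and second fundamental form $\gamma$, and the outward derivative of $f$ along it is $2$.
\end{lemm}

\begin{proof}
The Bochner formula gives
\begin{equation}\label{eq:bochner}
\Delta P=-2|\nabla^2V-Vg|^2 .
\end{equation}
By the expansion of $V$, the function $P$ tends to $s_\gamma/6\geq1$ at the boundary, so $P\geq1$. The conformal change formula gives
$$ \bar s=-12(1+V)^2+6(1+V)\Delta V-12|dV|^2=12(P-1). $$
Since $df=2\rho^2dV$, we have $|df|^2_{\bar g}=4\rho^2(V^2-P)$ and
$$ \bar\Delta f=\rho^{-2}\big(\Delta f+2\langle d\log\rho,df\rangle\big)=8V-8\rho|dV|^2=8+8\rho(P-1). $$
This proves (\ref{eq:bar}). The boundary statements follow from $\rho=x-x^2+O(x^3)$, which gives
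\begin{equation}\label{eq:collar}
\bar g=(1-2x)(dx^2+\gamma)+O(x^2).
\end{equation}
\end{proof}

The divergence theorem now gives, for any function $w$,
\begin{equation}\label{eq:div}
2\int_Yw=\int_M\Big(\big(8+\tfrac23\rho\bar s\big)w+\langle df,dw\rangle_{\bar g}\Big)d\bar v .
\end{equation}
In particular, for $w=1$,
\begin{equation}\label{eq:vol}
\Vol(M,\bar g)\leq\tfrac14\Vol(Y,\gamma).
\end{equation}

\subsection*{The criterion}
The next proposition involves only a scalar function. Spinors will serve to produce it.

\begin{prop}\label{prop:limit}
Let $(M_j,g_j)$ be fillings of manifolds $(Y_j,\gamma_j)$ satisfying (\ref{eq:hyp}), with $y$ and $\delta$ fixed. Suppose there are functions $u_j\geq0$ in $H^1(\bar M_j)$ such that
\begin{equation}\label{eq:u}
\int_{Y_j}u_j^2=1,\qquad \epsilon_j:=\int_{M_j}\Big(|du_j|^2_{\bar g_j}+\tfrac14\bar s_ju_j^2\Big)d\bar v_j\longrightarrow0 .
\end{equation}
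Then, for a subsequence and suitable base points, $(M_j,g_j)$ converges to $\HH^4/\Gamma'$, where $\Gamma'\subset O(4)$ is a nontrivial finite group acting freely on $S^3$. Moreover $V_j\to\cosh d(p,\cdot)$ locally uniformly, where $p$ is the singular point, and $u_j$ tends to a positive constant in $L^2$ on bounded sets.
\end{prop}

\begin{proof}
We first show that the mass of $u_j$ does not escape to the boundary. Put $I_j=\int u_j^2\,d\bar v_j$. Apply (\ref{eq:div}) to $w=u_j^2$. As $|df|_{\bar g}\leq2$, we get $|2-8I_j|\leq C(\epsilon_j+\sqrt{\epsilon_jI_j})$, so $I_j\to\frac14$. Apply it next to $w=f_ju_j^2$ and use (\ref{eq:bar}): this gives $2=12\int f_ju_j^2\,d\bar v_j+o(1)$. Therefore
$$ \int(1-f_j)u_j^2\,d\bar v_j\longrightarrow\tfrac1{12}. $$
The region $f_j>\frac56$ contributes at most $\frac16I_j$ to this integral. Its complement is $K_j=\{V_j\leq11\}$, so
\begin{equation}\label{eq:mass}
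\int_{K_j}u_j^2\,d\bar v_j\geq\tfrac1{24}-o(1).
\end{equation}

From now on, balls are taken for $g_j$. Since $|d\log V_j|\leq1$, the metrics $g_j$ and $\bar g_j$ are uniformly equivalent within any fixed distance of $K_j$. By (\ref{eq:LQS}), a ball of radius $\frac12$ centred in $K_j$ thus has $\bar g_j$-volume bounded below. By (\ref{eq:vol}), the number of disjoint such balls is bounded. So $K_j$ is covered by a bounded number of unit balls centred in $K_j$. By (\ref{eq:mass}), on one of them, say $B_1(p_j)$, the integral of $u_j^2$ is bounded below.

Pass to a subsequence for which $(M_j,g_j,p_j)$ converges to an orbifold $(X,g)$. We may assume that $V_j\to V$ locally uniformly, and smoothly on the regular part. The limit is a locally bounded solution of $\Delta V=4V$, so it is smooth in orbifold charts. By (\ref{eq:u}) and the Poincar\'e inequality, we may also assume that $u_j$ tends to a constant $c$ in $L^2$ on bounded sets. The choice of $p_j$ gives $c>0$. Since $\int\bar s_ju_j^2\,d\bar v_j\to0$, the limit has $\bar s=0$, that is $P=1$. With (\ref{eq:bochner}), we obtain
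$$ \nabla^2V=Vg,\qquad |dV|^2=V^2-1 . $$

We now use Obata's classical argument. An isolated singular point is critical for $V$, so $V=1$ there. On $\{V>1\}$, the function $r$ defined by $V=\cosh r$ has a gradient of length $1$. Following it downwards, we reach by completeness a point $p$ where $V=1$. Along the geodesics issued from $p$ one has $V''=V$, hence $V=\cosh d(p,\cdot)$. In particular, $X\setminus\{p\}$ is smooth. There $\nabla^2r=\coth r\,(g-dr^2)$, so $g=dr^2+\sinh^2r\,h$ for a fixed metric $h$. Letting $r\to0$ shows that $h$ is the round metric of $S^3/\Gamma'$, where $\Gamma'$ is the local group at $p$. Thus $X=\HH^4/\Gamma'$.

If $\Gamma'$ were trivial, $(X,\bar g)$ would be the Euclidean unit ball, and $\liminf\Vol(M_j,\bar g_j)\geq\pi^2/2$. This contradicts (\ref{eq:vol}) and (\ref{eq:hyp}).
\end{proof}

\section{Obstruction to bubbling}\label{sec:bubble}

For an oriented Einstein 4-manifold, $\bR_+=W_++\frac s{12}$ is an endomorphism of the bundle $\Omega_+$ of self-dual forms. We call an oriented Ricci-flat orbifold \emph{hyperk\"ahler} if $\Omega_+$ is trivialized by parallel forms on the regular part. This implies $W_+=0$.

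\begin{prop}\label{prop:bubble}
Let $(M_j,g_j,p_j)$ be complete oriented manifolds with $\Ric(g_j)=-3g_j$, converging to an orbifold $(X,g,p)$ on which $W_+=0$. If every blow-up at $p$ is hyperk\"ahler, then $p$ is a smooth point.
\end{prop}

Fix $r_0\leq\frac12$ such that $B_{3r_0}(p)\setminus\{p\}$ is smooth, and let $B_j$ be the closed ball of radius $2r_0$ around $p_j$. The first step is that $W_+$ does not see the bubbles, at any scale.

\begin{lemm}\label{lem:W}
Under the hypotheses of proposition \ref{prop:bubble}, $\max_{B_j}|W_+(g_j)|\to0$.
\end{lemm}

\begin{proof}
Let $w_j=|W_+(g_j)|$ attain its maximum $Q_j$ on $B_j$ at $q_j$. Suppose that $Q_j\geq c>0$ along a subsequence. Since $w_j\to0$ away from $p$, we have $q_j\to p$. Put $t_j=\min(r_0,Q_j^{-1/2})$, so that $B_{t_j}(q_j)\subset B_j$ for large $j$. The Weitzenb\"ock formula for the Weyl tensor of an Einstein metric gives $\Delta w_j\geq-C(1+w_j)w_j$. On $B_{t_j}(q_j)$ this implies $\Delta w_j\geq-2Ct_j^{-2}w_j$, so (\ref{eq:mean}) yields
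\begin{equation}\label{eq:W}
\fint_{B_{t_j}(q_j)}\Big(\frac{w_j}{Q_j}\Big)^2\geq c'>0 .
\end{equation}
A subsequence of $(M_j,t_j^{-2}g_j,q_j)$ converges either to a rescaling of $X$ or to a blow-up at $p$. In both cases the limit has $W_+=0$, so $t_j^2w_j\to0$ locally uniformly on its regular part. Since $t_j^2Q_j\geq\min(cr_0^2,1)$, the same holds for $w_j/Q_j$. But $w_j/Q_j\leq1$ on the whole ball, and small neighbourhoods of the singular points have small volume. So the left side of (\ref{eq:W}) tends to $0$, a contradiction.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:bubble}]
Suppose that $p$ is singular. Then $t_j^{-2}:=\max_{B_j}|\Rm(g_j)|$ tends to infinity along a subsequence, and it is attained at points $q_j\to p$. The metrics $h_j=t_j^{-2}g_j$, based at $q_j$, subconverge smoothly to a blow-up $(Z,h)$ which is a nonflat manifold. By hypothesis it is hyperk\"ahler, with K\"ahler forms $\omega_1,\omega_2,\omega_3$.

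Kronheimer \cite{Kro} proved that a hyperk\"ahler ALE 4-manifold is diffeomorphic to the minimal resolution of a Kleinian singularity, and that no integral homology class of square $-2$ is annihilated by all three K\"ahler classes. As $Z$ is not flat, it therefore contains an embedded 2-sphere $\Sigma$ such that
\begin{equation}\label{eq:period}
\Big(\int_\Sigma\omega_1,\int_\Sigma\omega_2,\int_\Sigma\omega_3\Big)\neq0 .
\end{equation}
We regard $h_j$ as a metric near $\Sigma$, converging to $h$.

Let $(\sigma_a)$ be an oriented orthogonal frame of $\Omega_+(h_j)$ with $|\sigma_a|^2=2$. Write $\nabla\sigma_a=\varepsilon_{abc}A_b\otimes\sigma_c$. Because $h_j$ is Einstein, the curvature of $\Omega_+$ is given by $\bR_+$ alone (see \cite[\S2]{FKS}):
\begin{equation}\label{eq:F}
F_a:=dA_a-\tfrac12\varepsilon_{abc}A_b\wedge A_c=c_0\,\bR_+(h_j)\sigma_a ,
\end{equation}
where $c_0\neq0$ is a normalization constant. By lemma \ref{lem:W}, $\bR_+(h_j)=-t_j^2(1+o(1))$ uniformly on $\Sigma$.

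The restriction of $\Omega_+(h_j)$ to $\Sigma$ thus has curvature $O(t_j^2)$. We claim that it has a global frame with $A=O(t_j^2)$. Cover $\Sigma$ by two fixed discs meeting in an annulus. Radial parallel transport gives a frame on each disc with connection form $O(t_j^2)$. The transition function then has derivative $O(t_j^2)$. After a constant rotation of one frame, it is $\exp\xi$ with $|\xi|+|d\xi|=O(t_j^2)$. Cutting off $\xi$ patches the two frames, and proves the claim.

Integrate (\ref{eq:F}) over $\Sigma$ in this frame:
$$ 0=\int_\Sigma dA_a=-c_0t_j^2\Big(\int_\Sigma\sigma_a+o(1)\Big)+O(t_j^4). $$
Hence $\int_\Sigma\sigma_a\to0$ for $a=1,2,3$. On the other hand $A\to0$, so a subsequence of the frames converges uniformly to a parallel frame of $\Omega_+(h)|_\Sigma$. Such a frame is a constant rotation of $(\omega_a)$. This contradicts (\ref{eq:period}).
\end{proof}

\begin{rema*}
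The last computation says that $\bR_+$ must annihilate the vector of periods of the bubble, which is how (\ref{eq:wall}) arises in \cite{Biq13}. It is also close to the adjunction inequality of Fine and Panov \cite{FinPan} for definite connections. Lemma \ref{lem:W} lets us apply it on the deepest bubble, without analysing the necks or the other bubbles.
\end{rema*}

\section{Spin fillings}\label{sec:spin}

We write $D:S_+\to S_-$ for the Dirac operator. A nonzero parallel section of $S_+$ trivializes $\Omega_+$ by parallel forms. The following Liouville lemma is a variant of Witten's argument, as used by Nakajima \cite{Nak} on ALE spaces.

\begin{lemm}\label{lem:liouville}
Let $Z$ be a Ricci-flat ALE orbifold whose regular part is spin, and let $d$ be the distance to a fixed point. Let $\phi$ be a section of $S_+$ on the regular part, with $D\phi=0$ and $|\phi|\leq C(1+d)^{1/2}$. Then $\phi$ is parallel.
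\end{lemm}

\begin{proof}
On the universal cover of the end, $D=D_0+O(r^{-4})\partial+O(r^{-5})$, where $D_0$ is the Euclidean operator. Elliptic estimates give $\partial\phi=O(r^{-1/2})$. If $\chi$ is a cut-off equal to $1$ near infinity, then $D_0(\chi\phi)=O(r^{-9/2})$ on $\R^4$. Convolution with the fundamental solution of $D_0$, which is $O(r^{-3})$, gives $\xi=O(r^{-3})$ with $D_0\xi=D_0(\chi\phi)$. The components of $\chi\phi-\xi$ are harmonic with sublinear growth, hence constant. So $\phi=\phi_\infty+O(r^{-3})$, and elliptic estimates give $\nabla\phi=O(r^{-4})$.

By the Lichnerowicz formula, $\nabla^*\nabla\phi=0$. Integrate against $\phi$. The boundary term on a large sphere is $O(r^{-1})$. The singular points do not contribute, since $\phi$ is bounded near them and points have zero capacity. Thus $\int|\nabla\phi|^2=0$.
\end{proof}

We use this to carry a harmonic spinor from the unit scale down to all smaller scales.

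\begin{lemm}\label{lem:doubling}
Let $(M_j,g_j,p_j)$ be complete spin manifolds with $\Ric(g_j)=-3g_j$, converging to $(X,g,p)$. Let $\phi_j$ be sections of $S_+$ with $D\phi_j=0$. Suppose that $|\phi_j|$ converges in $L^2$ near $p$ to a continuous function $w$ with $w(p)>0$. Then every blow-up at $p$ is hyperk\"ahler.
\end{lemm}

\begin{proof}
Choose a small $r_0\leq\frac12$ such that $\max w^2\leq\frac32\min w^2$ on $B_{3r_0}(p)$. Fix $q_j\to p$ and put $m_j(r)=\fint_{B_r(q_j)}|\phi_j|^2$. Call a sequence $t_j\to0$ \emph{admissible} if, for large $j$,
\begin{equation}\label{eq:doubling}
m_j(2r)<2m_j(r)\quad\text{for all }r\in[t_j,r_0].
\end{equation}

Let $t_j$ be admissible. Then $m_j(t_j)>0$, and $m_j(2^kt_j)\leq2^km_j(t_j)$ as long as $2^kt_j\leq2r_0$. The Lichnerowicz formula gives $\Delta|\phi_j|\geq-3|\phi_j|$. By (\ref{eq:mean}), the spinors $m_j(t_j)^{-1/2}\phi_j$ are bounded by $C2^{k/2}$ on $B_{2^{k-1}t_j}(q_j)$. On a blow-up at the scale $t_j$, they subconverge to a harmonic spinor satisfying the bound of lemma \ref{lem:liouville}, so the limit is parallel. The uniform bounds ensure that averages over balls converge. The limit therefore has length $1$, and in particular
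\begin{equation}\label{eq:ratio}
m_j(t_j/2)/m_j(t_j)\longrightarrow1 .
\end{equation}
Thus blow-ups at admissible scales are hyperk\"ahler.

It remains to see that every sequence $t_j\to0$ is admissible. Otherwise, along a subsequence, there is a largest $r_j\in(0,r_0]$ with $m_j(2r_j)\geq2m_j(r_j)$. By the $L^2$ convergence and the choice of $r_0$, the $r_j$ have no positive limit point. So $r_j\to0$, and $t_j=2r_j$ is admissible by maximality. This contradicts (\ref{eq:ratio}).
\end{proof}

\begin{proof}[Proof of theorem \ref{th:gap}]
Let $(M,g)$ be a spin filling of $(Y,\gamma)$, with $s_\gamma\geq6$. We use the boundary value problem of Hijazi, Montiel and Zhang \cite{HMZ} on $(\bar M,\bar g)$. By lemma \ref{lem:V}, the boundary has mean curvature $3$, so the integrated Lichnerowicz formula reads
\begin{equation}\label{eq:reilly}
\int_M\Big(|\bar\nabla\psi|^2+\tfrac14\bar s|\psi|^2-|\bar D\psi|^2\Big)d\bar v=\int_Y\Big(\langle\cD\psi,\psi\rangle-\tfrac32|\psi|^2\Big).
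\end{equation}
Here $S_+|_Y$ and $S_-|_Y$ are two copies of the spinor bundle of $Y$. The operator $\cD$ is the Dirac operator of $\gamma$ on one copy, and its opposite on the other. It is invertible because $s_\gamma>0$. Reversing the orientation if necessary, we may assume that there is a nonzero section $\psi_0$ of $S_+|_Y$ with $\cD\psi_0=\lambda\psi_0$ and $0<\lambda\leq\frac32+\epsilon$.

Let $\pi_+$ be the projection on the positive spectrum of $\cD$. The Atiyah--Patodi--Singer condition $\pi_+\psi=0$ is elliptic for $\bar D$ on $S_+$, and its adjoint is the same condition on $S_-$ \cite{APS}. (By conformal covariance this problem is equivalent to the one for the smooth metric $x^2g$, so the finite regularity of $\bar g$ is harmless.) Both kernels vanish by (\ref{eq:reilly}), since $\bar s\geq0$. We can therefore solve
$$ \bar D\psi=0,\qquad \pi_+(\psi|_Y)=\psi_0 . $$
Multiply $\psi$ and $\psi_0$ by a constant so that $\int_Y|\psi|^2=1$. The negative modes of $\psi|_Y$ contribute negatively to (\ref{eq:reilly}), hence
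\begin{equation}\label{eq:energy}
\int_M\Big(|\bar\nabla\psi|^2+\tfrac14\bar s|\psi|^2\Big)d\bar v\leq\big(\lambda-\tfrac32\big)\int_Y|\psi_0|^2\leq\epsilon .
\end{equation}

Suppose now that the theorem is false. We get fillings $(M_j,g_j)$ and spinors $\psi_j$ satisfying (\ref{eq:energy}), with right side tending to $0$. By Kato's inequality, $u_j=|\psi_j|$ satisfies (\ref{eq:u}). Proposition \ref{prop:limit} gives a subsequence converging to $\HH^4/\Gamma'$, with a singular point $p$. By conformal covariance, $\phi_j=\rho_j^{3/2}\psi_j$ is harmonic for $g_j$. Its length tends in $L^2$ on bounded sets to $c(1+\cosh d(p,\cdot))^{-3/2}$, with $c>0$. By lemma \ref{lem:doubling}, all blow-ups at $p$ are hyperk\"ahler. Proposition \ref{prop:bubble} then says that $p$ is smooth, a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{th:main}, spin case]
The round $S^3/\Gamma$ has $s=6$, a positive Yamabe constant, and volume at most $\pi^2$. For the standard spin structure, the constant spinors of $\R^4/\Gamma$ restrict to eigenspinors with $|\lambda|=\frac32$. All these quantities depend continuously on the metric in the $C^2$ topology. If $\gamma$ is close enough to the round metric, a constant rescaling close to $1$ achieves $s_\gamma\geq6$, and theorem \ref{th:gap} applies. This proves (1). The two spin structures of $\R P^3$ are exchanged by an orientation-reversing isometry, so both have an eigenvalue with $|\lambda|=\frac32$. This proves the spin part of (2).
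\end{proof}

\section{The $A_1$ singularity}\label{sec:A1}

We turn to the definite fillings of $\R P^3$, oriented so that $b_+(M)=0$. Here the blow-ups are determined by topology, through the Hitchin--Thorpe inequality for ALE spaces, as in \cite{Nak,Ozu22}.

\begin{lemm}\label{lem:definite}
Let $(M_j,g_j,p_j)$ be complete oriented manifolds with $\Ric(g_j)=-3g_j$ and $b_+(M_j)=0$, converging to $(X,g,p)$. If the local group at $p$ is $\Z_2$, then every blow-up at $p$ is hyperk\"ahler.
\end{lemm}

\begin{proof}
By volume convergence and the Bishop--Gromov inequality, a blow-up $Z$ has asymptotic volume ratio at least $\frac12$. If $Z$ has a singular point, equality holds in the Bishop--Gromov inequality at that point, so $Z=\R^4/\Z_2$. If $Z$ is smooth and flat, it is $\R^4$. Both are hyperk\"ahler.

Otherwise $Z$ is smooth and nonflat, with group $\Z_2$ at infinity. It is simply connected, since a nontrivial cover would have volume ratio at least $1$ and would be flat. A compact core of $Z$ has boundary $\R P^3$, so its intersection form has determinant $\pm2$, and $b_2(Z)\geq1$. This core embeds in $M_j$, so the form is negative definite. The eta invariant of $\R P^3$ vanishes, and the Gauss--Bonnet and signature formulas give
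$$ \frac1{2\pi^2}\int_Z|W_+|^2=2\chi(Z)+3\tau(Z)-1=1-b_2(Z)\leq0 . $$
So $\Omega_+$ is flat, and $Z$ is hyperk\"ahler.
\end{proof}

A sequence with a 4-dimensional Gromov--Hausdorff limit does not collapse \cite{CheCol}. With proposition \ref{prop:bubble}, we obtain Anderson's conjecture with no hypothesis at infinity.

\begin{coro}\label{cor:anderson}
The orbifold $\HH^4/\Z_2$ is not a pointed Gromov--Hausdorff limit of complete oriented 4-manifolds with $\Ric=-3g$ and $b_+=0$. \qed
\end{coro}

To apply proposition \ref{prop:limit}, we still need the function $u$. We take the length of a spin$^c$ harmonic spinor, for a connection with harmonic curvature, in the manner of \cite{GurLeB}. Let $\gamma_0$ be the round metric of $Y=\R P^3$.

\begin{lemm}\label{lem:spinc}
There are $\eta_0,C>0$ with the following property. Suppose that $s_\gamma\geq6$ and $\eta:=\|\gamma-\gamma_0\|_{C^2}\leq\eta_0$. Then, on any oriented filling of $[\gamma]$ with $b_+(M)=0$, there is $u\geq0$ in $H^1(\bar M)$ such that
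$$ \int_Y(u-1)^2+\int_M\Big(|du|^2_{\bar g}+\tfrac14\bar su^2\Big)d\bar v\leq C\eta . $$
\end{lemm}

\begin{proof}
\emph{An ALE extension.} On $E=[1,\infty)\times Y$, take the metric $dr^2+r^2\gamma^{(r)}$, where $\gamma^{(r)}$ interpolates by a fixed cut-off between $\gamma$ for $r\leq2$ and $\gamma_0$ for $r\geq3$. It is flat for $r\geq3$, and its scalar curvature is bounded by $C\eta$ in absolute value. Attach $E$ to $(\bar M,\bar g)$ by setting $r=e^{-x}$. By (\ref{eq:collar}), we get a $C^{1,1}$ metric on $N=\bar M\cup E$. This regularity suffices for the $H^1$ theory below.

\emph{The index.} Let $\dot H^1$ be the completion of the compactly supported sections for the norm $\|\nabla\cdot\|_{L^2}$. Take a spin$^c$ structure on $N$, with first Chern class $c$. Since $Y$ is a rational homology sphere, $c$ has an $L^2$ harmonic representative, which is anti-self-dual because $b_+=0$. By conformal invariance, this form extends over the orbifold point added to $N$ by inversion, so it is $O(r^{-4})$. The determinant bundle thus has a connection with $F_+=0$, which on the end differs from a flat connection by a form $a=O(r^{-3})$.

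The operator $D:\dot H^1(S_+)\to L^2(S_-)$ is Fredholm. By \cite{APS},
\begin{equation}\label{eq:index}
\ind D=\tfrac18\big(c^2-\tau(M)\big)+\kappa(\mathfrak t),
\end{equation}
where $\kappa$ depends only on the spin$^c$ structure $\mathfrak t$ of the end. There are two such structures $\mathfrak t_\pm$. Both are spin, and for $\mathfrak t_\pm$ the group $\Z_2$ acts trivially on $S_\pm$. The Eguchi--Hanson space is spin, with end $\mathfrak t_+$ and $\tau=-1$. With the opposite orientation it has end $\mathfrak t_-$ and $\tau=1$. In both cases the index vanishes by the Lichnerowicz formula. Hence $\kappa(\mathfrak t_\pm)=\mp\frac18$.

We now choose the spin$^c$ structure. Since $\R P^3$ has an orientation-reversing diffeomorphism, we can close up $\bar M$ with the disc bundle of Euler number $-2$ over $S^2$, and get a closed negative definite manifold. By Donaldson's theorem \cite{Don}, which holds for any fundamental group, its intersection form has an orthogonal basis $e_0,\dots,e_b$ with $e_i^2=-1$, where $b=b_2(M)$. The zero section has square $-2$, so we may assume that its class is $e_0+e_1$. Take a spin$^c$ structure whose first Chern class is $e_0+\dots+e_b$ modulo torsion, and restrict it to $M$. Then $c^2=-(b-1)$ and $\tau(M)=-b$. Formula (\ref{eq:index}) gives $\ind D=\frac18\mp\frac18$. This is an integer, so $\mathfrak t=\mathfrak t_+$ and $\ind D=0$.

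\emph{The spinor.} As $F_+=0$, we have $D^*D=\nabla^*\nabla+\frac s4$ on $S_+$. The scalar curvature is nonnegative outside the region $1\leq r\leq3$. For a function $v$ on $E$ which is the restriction of an element of $\dot H^1$, the Hardy and trace inequalities give
\begin{equation}\label{eq:hardy}
\int_Yv^2+\int_{1\leq r\leq3}v^2\leq C\int_E|dv|^2 ,
\end{equation}
with $C$ independent of $M$. With Kato's inequality, this shows that $D$ is injective if $\eta_0$ is small. Its index is zero, so it is surjective.

Since $\mathfrak t=\mathfrak t_+$, the bundle $S_+$ is trivialized on the flat end by constant spinors. Let $\psi_\infty$ be one of them, of length $1$, and let $\chi$ be a cut-off supported in the flat end and equal to $1$ near infinity. Then $D(\chi\psi_\infty)\in L^2$, so there is $\psi\in\chi\psi_\infty+\dot H^1$ with $D\psi=0$. Consider
$$ Q(\psi)=\int_N\Big(|\nabla\psi|^2+\tfrac14s|\psi|^2-|D\psi|^2\Big). $$
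By the Lichnerowicz formula, $Q$ is unchanged when one adds a compactly supported spinor. By density, $Q(\psi)=Q(\chi\psi_\infty)$. Integrating by parts, with $\nu$ the outward normal,
$$ Q(\chi\psi_\infty)=\lim_{R\to\infty}\frac12\int_{r=R}\big\langle(\nu\wedge a)\cdot\psi_\infty,\psi_\infty\big\rangle . $$
Clifford multiplication by a 2-form is trace-free on $S_+$. The values of $Q$ for the two elements of an orthonormal basis of constant spinors thus add up to $0$, and we can choose $\psi_\infty$ so that $Q(\psi)\leq0$.

Put $u=|\psi|$. Kato's inequality gives
$$ \int_N|du|^2+\frac14\int_M\bar su^2\,d\bar v\leq C\eta\int_{1\leq r\leq3}u^2 . $$
By (\ref{eq:hardy}) for $v=u-1$, the right side is at most $C\eta\big(1+\int_E|du|^2\big)$. For small $\eta_0$ we absorb the last term, so the left side is at most $C\eta$. A second use of (\ref{eq:hardy}) bounds $\int_Y(u-1)^2$.
\end{proof}

\begin{proof}[End of the proof of theorem \ref{th:main}]
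Suppose that $\gamma_j\to\gamma_0$ in $C^2$, and that $[\gamma_j]$ has a filling $(M_j,g_j)$ with $b_+(M_j)=0$. After constant rescalings tending to $1$, we have $s_{\gamma_j}\geq6$. Normalizing the functions of lemma \ref{lem:spinc} gives (\ref{eq:u}). By proposition \ref{prop:limit}, a subsequence converges to $\HH^4/\Gamma'$ with $\Gamma'\neq1$. The Yamabe constant of $\gamma_0$ is $2^{-2/3}\cY(S^3)$, so the factor in (\ref{eq:LQS}) tends to $\frac12$. Volume convergence then gives $|\Gamma'|\leq2$. Thus $\Gamma'=\Z_2$, which contradicts corollary \ref{cor:anderson}.
\end{proof}

\section{Other conformal infinities}\label{sec:other}

The metrics of Page and Pope \cite{PagPop} show what the hypotheses of theorem \ref{th:main} are for. Let $\theta_i$ be the invariant forms on $S^3$ for which the unit round metric is $\frac14\sum\theta_i^2$. For $n>0$ and $m\in\R$, the metric
$$ g=\frac{dr^2}U+(r^2-n^2)(\theta_1^2+\theta_2^2)+4n^2U\theta_3^2, $$
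where
$$ U=\frac{r^4+(1-6n^2)r^2-2mr+n^2(1-3n^2)}{r^2-n^2}, $$
satisfies $\Ric(g)=-3g$. Its conformal infinity is the Berger metric $\theta_1^2+\theta_2^2+4n^2\theta_3^2$. Given $r_0>n$, choose $m$ so that $U(r_0)=0$; then $U>0$ for $r>r_0$. Divide by the subgroup $\Z_k$ of the Hopf circle. The metric closes up smoothly at $r=r_0$, on the complex line bundle of degree $-k$ over $S^2$, exactly when
$$ U'(r_0)=\frac{1+3(r_0^2-n^2)}{r_0}=\frac k{2n}. $$

\subsection*{Berger metrics on $\R P^3$}
For $k=2$, the solution is $r_0=\frac1{3n}-n$, and $r_0>n$ means $4n^2<\frac23$. These Berger classes have a filling on $T^*S^2$, which is both spin and definite. They are joined to the round class through Berger metrics of positive scalar curvature. So the conclusion of theorem \ref{th:main} fails farther away in the same component of positive classes, in agreement with the wall-crossing picture of \cite{Biq16,Biq17}.

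\subsection*{Round lens spaces}
For $4n^2=1$ and $k\geq3$, one can take $r_0=\frac16(k+\sqrt{k^2-3})>\frac12$. Thus the round $S^3/\Z_k$, which is isometric to a quotient by a subgroup of $SU(2)$, has a definite filling. For odd $k$ this filling is not spin. For even $k$ it is spin, and by theorem \ref{th:main} it induces the nonstandard spin structure on its boundary. The condition on the spin structure in (1) therefore cannot be dropped, and (2) fails for every larger cyclic group.

\end{document}
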